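\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Poi}{\mathcal{P}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Almost $L^p$ Regularity of the Bergman Projection]{Almost $L^p$ Regularity of the Bergman Projection on Smooth Pseudoconvex Domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every smoothly bounded pseudoconvex domain in $\C^2$, of finite type or not, the Bergman projection maps $L^p$ to $L^q$ for all $q<p$ in an interval around $2$. The interval is given by the Diederich--Forn\ae ss index, and it is $[1,\infty]$ when the index is at least $1/2$. We prove corresponding Sobolev and H\"older estimates, and show that one cannot take $q=p$.
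\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and Problems}
Let $\Omega$ be a bounded domain in $\C^n$. Its \textit{Bergman projection} $\B_\Omega$ is the orthogonal projection of $L^2(\Omega)$ onto the subspace of holomorphic functions. The $L^p$ regularity problem of \cite{Zey13} asks for which $p$ this operator is bounded on $L^p(\Omega)$. When it is unbounded, one wants to know how much integrability it loses. We study this question for pseudoconvex domains with smooth, that is $C^\infty$, boundary.

\begin{enumerate}
\item[] \textbf{Almost $L^p$ Regularity Problem.} Given a smoothly bounded pseudoconvex domain $\Omega$, find the exponents $p$ such that $\B_\Omega$ is bounded from $L^p(\Omega)$ to $L^q(\Omega)$ for every $q<p$.
\end{enumerate}

Our results are stated in terms of the following invariant.

\begin{definition}
The Diederich--Forn\ae ss index $\eta(\Omega)$ is the supremum of all $\eta\in(0,1)$ for which $\Omega$ has a smooth defining function $\rho$ with $-(-\rho)^\eta$ plurisubharmonic on $\Omega$. We put
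\[
\kappa(\Omega)=\frac{\eta(\Omega)}{1-\eta(\Omega)}\in[0,\infty].
\]
\end{definition}

The index of a smoothly bounded pseudoconvex domain is always positive \cite{DF77}. It equals $1$ when the boundary has Catlin's property (P) \cite{Sib87}. In $\C^2$ it also equals $1$ when some defining function is plurisubharmonic on the boundary \cite{FH07}. We write $p'$ for the exponent conjugate to $p$, $W^{s,p}$ for the Sobolev--Slobodeckij spaces, and $\Lambda_s$ for the H\"older--Zygmund spaces.

\subsection{Background}
On smooth pseudoconvex domains of finite type in $\C^2$, the projection is bounded on $L^p$ for $1<p<\infty$; see \cite{NRSW89} and \cite{McN94}. The proofs use pointwise estimates for the Bergman kernel, and these rely on finite type. H\"older estimates, and the theory of the $\dbar$-Neumann problem on such domains, are in \cite{FK88} and \cite{CNS92}.

Without smoothness or pseudoconvexity the picture is different. Zeytuncu \cite{Zey13} found non-smooth pseudoconvex domains in $\C^2$ for which only $p=2$ is allowed. He obtained them from weighted projections on the disc of the kind studied by Dostani\'c \cite{Dos04}. The problem for radial weights has now been settled by Li and Wang \cite{LW26}. On the irrational Hartogs triangles of Edholm and McNeal \cite{EM17}, and on a smooth non-pseudoconvex domain of Barrett \cite{Bar84}, there is for each $q>2$ a bounded function whose projection is not in $L^q$.

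For general smooth pseudoconvex domains, the established theory is an $L^2$ theory. The projection is bounded on $W^{s,2}$ for $0\le s<\eta(\Omega)/2$ \cite{BC00}; see also \cite{Koh99}. In $\C^2$ it is bounded on every $W^{s,2}$, $s\geq0$, when $\eta(\Omega)=1$ \cite{LS22}. On the worm domain it is irregular \cite{Bar92}, \cite{Chr96}. Sobolev embedding turns such estimates into $L^p$--$L^q$ estimates with a definite gap between $p$ and $q$; see \cite{HZ19} and the survey \cite{Zey20}. Problems 2 and 3 of that survey ask whether every smooth pseudoconvex domain has a nontrivial interval of $L^p$ boundedness, and for which domains the interval is $(1,\infty)$.

\subsection{Outline and Results}
The main theorem says that in $\C^2$ there is always an interval on which the gap is arbitrarily small.

\begin{theorem}\label{One}
Let $\Omega\subset\C^2$ be a smoothly bounded pseudoconvex domain, and set
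\[
p_0=\frac{2-3\eta(\Omega)}{1-2\eta(\Omega)}>2\quad\text{if }\eta(\Omega)<\tfrac12,
\qquad p_0=\infty\quad\text{if }\eta(\Omega)\geq\tfrac12 .
\]
Then $\B_\Omega$ is bounded from $L^p(\Omega)$ to $L^q(\Omega)$ whenever $p_0'\le q<p\le p_0$.
\end{theorem}

Nothing is assumed about the type, and the boundary may contain analytic discs or Levi flat open sets. When $\eta(\Omega)\ge1/2$, the projection of a bounded function lies in every $L^q$ with $q<\infty$. By the examples of \cite{EM17} and \cite{Bar84}, neither smoothness nor pseudoconvexity can be dropped from the theorem. The same proof controls derivatives.

\begin{theorem}\label{Two}
Let $\Omega\subset\C^2$ be a smoothly bounded pseudoconvex domain. Suppose that $2\le p<\infty$ and
\begin{equation}\label{range}
0\le s<\kappa(\Omega)\Big(1-\frac1p\Big)-\Big(1-\frac2p\Big).
\end{equation}
Then $\B_\Omega$ is bounded from $W^{s+\eps,p}(\Omega)$ to $W^{s,p}(\Omega)$ for every $\eps>0$.
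\end{theorem}

\begin{corollary}\label{Holder}
For $0<s<\kappa(\Omega)-1$ and $\eps>0$, the projection is bounded from $\Lambda_{s+\eps}(\Omega)$ to $\Lambda_s(\Omega)$. If $\eta(\Omega)=1$, it is bounded from $W^{s+\eps,p}(\Omega)$ to $W^{s,p}(\Omega)$ for all $s\ge0$, $1<p<\infty$ and $\eps>0$.
\end{corollary}

Some restriction such as \eqref{range} is necessary, because the projection of the worm does not preserve $C^\infty(\overline\Omega)$ \cite{Chr96}. We do not know whether \eqref{range}, or the value of $p_0$ for $\eta(\Omega)<1/2$, is optimal. The small loss in Theorem \ref{One}, however, cannot be avoided.

\begin{proposition}\label{Three}
There is a smoothly bounded pseudoconvex domain $\Omega\subset\C^2$ with $\eta(\Omega)=1$ such that $\B_\Omega$ is bounded on $L^p(\Omega)$ only for $p=2$.
\end{proposition}

The proof of the two theorems uses no estimate of the Bergman kernel. In Section 2 we reduce to a scalar equation on the boundary, following Greiner--Stein \cite{GS77} and Chang--Nagel--Stein \cite{CNS92}. In Section 3 we replace the one essentially complex term of that equation by the generator of a sub-Markov semigroup. An energy estimate in $L^p$ then becomes possible, and the index supplies its positivity. This step has a predecessor in Berndtsson's use of Kato's inequality for the weighted $\dbar$-equation in one variable \cite{Ber96}. In Section 4 we return to the projection by a weighted estimate in the interior. It is local in nature, and it is responsible for the loss. Section 5 proves Proposition \ref{Three}. The details of two lemmas are in the appendices.

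\section{Reduction to the Boundary}

\subsection{Vector fields}
Fix $0<\eta<\eta(\Omega)$ and put $\kappa=\eta/(1-\eta)$. For a defining function $\rho$ write $\rho_j=\partial\rho/\partial z_j$ and $|\partial\rho|^2=|\rho_1|^2+|\rho_2|^2$. Near the boundary define
\begin{gather*}
L=\rho_2\partial_1-\rho_1\partial_2=X_1+iX_2,\qquad
N=|\partial\rho|^{-2}(\rho_{\bar1}\partial_1+\rho_{\bar2}\partial_2),\\
T=i(N-\bar N),\qquad \nu=N+\bar N,
\end{gather*}
where $X_1,X_2$ are real. Denote the coefficients of $L$ and $N$ by $L^j$ and $N^j$, and set
\[
c=\sum\rho_{j\bar k}L^j\overline{L^k},\qquad
\alpha=\sum\rho_{j\bar k}L^j\overline{N^k},\qquad
Q=-\RE(\bar L\alpha).
\]
The fields $X_1,X_2$ are divergence free and tangent to the level sets of $\rho$. So they are skew-symmetric for Lebesgue measure, and also for the measure $dS=d\sigma/|\nabla\rho|$ on each level set. We write $|Xu|^2=|X_1u|^2+|X_2u|^2$.

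\begin{lemma}\label{geometry}
One can choose $\rho$ and constants $t_0\in(0,1)$, $b_0>0$, $C_0>0$ so that on $\{-2t_0\le\rho\le0\}$ we have $c\ge0$, with $c>0$ where $\rho<0$, and
\begin{align}
[L,\bar L]&=\alpha\bar L-\bar\alpha L-icT,\label{comm}\\
[T,L]&\equiv\alpha T\quad\text{modulo }L,\bar L,\label{commT}\\
Q&\ge(\kappa-1)|\alpha|^2+b_0-C_0c.\label{DF}
\end{align}
\end{lemma}

The role of $\alpha$ in regularity theory goes back to Boas and Straube \cite{BS93}, and \eqref{DF} is a form of Liu's boundary description of the index \cite{Liu19}. Appendix A gives a direct proof.

\subsection{Conventions}
Until the last step of the proof we work on
\[
D=\{\rho<-t\},\qquad M=\partial D,\qquad \delta=-\rho-t,\qquad 0<t\le t_0 .
\]
The domain $D$ is strongly pseudoconvex. We use this only to know that certain functions are smooth on $\overline D$. The operators introduced below are built from vector fields and from elliptic problems, and they depend smoothly on $t\in[0,t_0]$. Accordingly, \textit{all constants are independent of $t$}.

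With $p$ fixed, $\|\cdot\|_{s,p}$ is the norm of $W^{s,p}(D)$. On $M$, $|\cdot|_r$ is the norm of the Bessel potential space $H^{r,p}$ and $[\cdot]_s$ is the norm of the Besov space $B^{s-1/p}_{p,p}$. For $\eps>0$,
\begin{equation}\label{embed}
[v]_s\le C|v|_{s+\eps-1/p},\qquad |v|_{s-1/p}\le C[v]_{s+\eps}.
\end{equation}

Let $\Poi$ be harmonic extension and $\Lambda$ the Dirichlet-to-Neumann operator. Let $\Psi^m$ denote the classical pseudodifferential operators of order $m$ on $M$. We use the calculus of Poisson operators \cite{BdM71}, normalized so that $\Poi$ has order $0$. In this calculus differentiation raises the order by one, multiplication by $\delta$ lowers it by one, and the boundary value of an operator of order $m$ belongs to $\Psi^m$. We need three standard estimates; see \cite{Gru90} and \cite[Section 4]{JK95}.
\begin{enumerate}
\item[(P1)] $\|\Poi v\|_{s,p}\approx[v]_s$ for $s\ge0$.
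\item[(P2)] If $K$ is a Poisson operator of order $m$ and $\gamma\ge0$, then $\|\delta^\gamma Kv\|_{L^p}\le C[v]_{m-\gamma}$.
\item[(P3)] If $F$ is harmonic and $k>s\ge0$ is an integer, then
\[
\|F\|_{s,p}\le C\big(\|\delta^{k-s}\nabla^kF\|_{L^p}+\|F\|_{L^2}\big).
\]
\end{enumerate}
For integer $\gamma$, (P2) is the $L^p$ continuity of Poisson operators. The other cases follow by interpolation.

For $\xi\in T^*M\setminus0$ put $\ell=\xi(L)$, $\tau=\xi(T)$ and $e=|\xi|/|\partial\rho|$. The field $T$ has length $1/|\partial\rho|$ and is orthogonal to $X_1,X_2$. Hence $e^2-\tau^2$ is a positive multiple of $|\ell|^2$. It follows that $e-\tau$ vanishes exactly on
\[
\Sigma=\{\ell=0,\ \tau>0\},
\]
and that it vanishes there to second order. Let $\Delta_0$ be the real second order operator on $M$ which has principal symbol $-e^2$, is symmetric for $dS$, and annihilates constants. Put
\[
E_\mu=(\mu^2-\Delta_0)^{1/2}\quad(\mu\ge1),\qquad E=E_1 .
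\]
These operators lie in $\Psi^1$ and have principal symbol $e$. Moreover $E_\mu-E\in\Psi^{-1}$.

Let $\Rem$ be the set of operators in $\Psi^0$ whose principal symbol vanishes on $\Sigma$. Since $\Sigma$ has one ray over each point, every element of $\Psi^0$ is a smooth function plus an element of $\Rem$. In computing the principal symbol of a commutator on $\Sigma$ we may replace $E$ by $-iT$. So \eqref{commT} gives, for real $r$,
\begin{equation}\label{conj}
E^rLE^{-r}\in L+r\alpha+\Rem,\qquad E^r\bar LE^{-r}\in\bar L+r\bar\alpha+\Rem .
\end{equation}

\subsection{The equations}

\begin{proposition}\label{reduction}
Let $f\in C^\infty(\overline D)$ and $h=\B_Df$. There are $g,g',v\in C^\infty(M)$ with the following properties.
\begin{enumerate}
\item $[g]_s+[g']_s\le C\|f\|_{s,p}$ for all $s\ge0$ and $1<p<\infty$. Also $\|v\|_{B^{-1/2}_{2,2}}\le C\|f\|_{L^2}$.
\item There are Poisson operators $K_0,K_1,K_2$ of order $0$ such that $V=K_0v$ satisfies, on $\{\delta<t_0\}$,
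\[
LV=h-\Poi g+K_1v,\qquad \bar NV=-|\partial\rho|^{-2}\Poi g'+K_2v .
\]
\item There are $R\in\Rem$ and $S_1,S_2\in\Psi^0$ such that, on $M$,
\[
h=g+(L+\alpha+R)v,\qquad (E+iT)v=S_1v+S_2g' .
\]
\end{enumerate}
The operators $K_j$, $R$, $S_j$ do not depend on $f$.
\end{proposition}

\begin{proof}
By the theory of the $\dbar$-Neumann problem \cite{Str10}, $f-h=\dbar^*u$ for a $\dbar$-closed form $u=u_1d\bar z_1+u_2d\bar z_2$ which is smooth on $\overline D$. We have $\|u\|_{L^2}\le C\|f\|_{L^2}$, with $C$ depending only on the diameter. Explicitly,
\[
h=f+\partial_1u_1+\partial_2u_2,\qquad \dbar_1u_2=\dbar_2u_1,\qquad \rho_1u_1+\rho_2u_2=0\ \text{ on }M .
\]
The first two equations give $\Delta u_j=-4\dbar_jf$. Let $u_j^0$ solve the same equation with zero boundary values. Then the functions
\[
U_j=u_j-u_j^0,\qquad F=f+\partial_1u_1^0+\partial_2u_2^0,\qquad F'=\dbar_2u_1^0-\dbar_1u_2^0
\]
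are harmonic, and
\begin{equation}\label{system}
h=F+\partial_1U_1+\partial_2U_2,\qquad \dbar_1U_2-\dbar_2U_1=F' .
\end{equation}
Let $g,g'$ be the boundary values of $F,F'$. The boundary condition on $u$ says that $U_j=\Poi(L^jv)$ for a function $v$. Part (1) follows from (P1) and the $W^{s,p}$ estimates for the Dirichlet problem.

On $\{\delta<t_0\}$ write $U_j=VL^j+V'N^j$, so that
\[
V=|\partial\rho|^{-2}\sum\overline{L^j}\,\Poi(L^jv),\qquad V'=\sum\rho_j\Poi(L^jv).
\]
Both are Poisson operators of order $0$ applied to $v$. The second has principal symbol zero, because $\sum\rho_jL^j=0$, and so it has order $-1$. Also $V=v$ and $V'=0$ on $M$. Now
\[
\partial_1U_1+\partial_2U_2=LV+NV'+\Big(\sum\partial_jN^j\Big)V',
\]
while $\dbar_1U_2-\dbar_2U_1$ equals $-|\partial\rho|^2\bar NV$ plus a smooth linear combination of $V$, $V'$ and $\nabla V'$. Substituting in \eqref{system} gives (2).

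On $M$ we have $2\bar NV=(|\partial\rho|^{-1}\Lambda+iT)v$ modulo $\Psi^0v$, and $|\partial\rho|^{-1}\Lambda-E\in\Psi^0$. This proves the second equation in (3).

For the first we must identify $NV'$ on $M$. The boundary value of $N\Poi$ is $A=\frac12(|\partial\rho|^{-1}\Lambda-iT)$. Since $\sum\rho_jL^j=0$,
\[
NV'\big|_M=\sum(N\rho_j)L^jv+\sum\rho_j[A,L^j]v .
\]
On $\Sigma$ the principal symbol of $[A,L^j]$ is $-iT(L^j)=(N-\bar N)(L^j)$. So the operator on the right has, on $\Sigma$, the principal symbol
\[
N\Big(\sum\rho_jL^j\Big)-\sum\rho_j\bar N(L^j)=\sum(\bar N\rho_j)L^j=\alpha .\qedhere
\]
\end{proof}

\section{An $L^p$ Estimate on the Boundary}

The operators in $\Rem$ are small in the following sense. The proof is in Appendix B.

\begin{lemma}\label{small}
For $R\in\Rem$, $1<p<\infty$, $\theta>0$ and $w\in C^\infty(M)$,
\[
|Rw|_0\le\theta|w|_0+C_\theta\big(|(E+iT)w|_{-1}+|w|_{-1}\big).
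\]
\end{lemma}

\begin{proposition}\label{boundary}
Let $2\le p<\infty$ and $-1/p\le r<(\kappa-1)/p'$. Then the functions in Proposition \ref{reduction} satisfy
\[
|v|_r\le C\big(|g|_r+|g'|_r+\|f\|_{L^2}\big).
\]
\end{proposition}

\begin{proof}
\textit{Step One.} The equations for $w=E^rv$.

Put $a=1+r$. Since $\bar Lh=0$ on $M$, Proposition \ref{reduction}(3) and \eqref{conj} give
\[
(\bar L+r\bar\alpha+R_1)\big((L+a\alpha+R_2)w+E^rg\big)=0,\qquad R_1,R_2\in\Rem .
\]
Write $R_1Lw=LR_1w+[R_1,L]w$. Near $\Sigma$ the principal symbol of $R_1$ is a combination of $\ell$ and $\bar\ell$. By \eqref{comm}, the principal symbol of $[R_1,L]$ on $\Sigma$ is therefore $c$ times a smooth function. With $\mathcal A=(\bar L+r\bar\alpha)(L+a\alpha)$ we obtain
\begin{equation}\label{eqA}
\mathcal Aw=L\varphi_1+\bar L\varphi_2+\varphi_3+c\,b_1w .
\end{equation}
The second equation of Proposition \ref{reduction}(3) gives, for each $\mu\ge1$,
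\begin{equation}\label{eqT}
-iTw=E_\mu w+b_2w+\varphi_4 .
\end{equation}
Here $b_1,b_2$ are smooth functions independent of $\mu$. Each $\varphi_j$ is a finite sum of terms in $\Rem w$, $\Psi^0E^rg$ and $\Psi^0E^rg'$.

The same equation shows that $|(E+iT)w|_{-1}\le C(|w|_{-1}+|g'|_r)$. By Lemma \ref{small}, the quantity $\Phi=\sum|\varphi_j|_0$ satisfies
\begin{equation}\label{Phi}
\Phi\le\theta|w|_0+C_{\theta,\mu}\big(|g|_r+|g'|_r+|w|_{-1}\big)\quad\text{for every }\theta>0 .
\end{equation}

\medskip\noindent\textit{Step Two.} The real part of $\mathcal A$.

Let $Y=\bar\alpha L+\alpha\bar L$. This is a real vector field with divergence $-2Q$. By \eqref{comm},
\[
\mathcal A=X_1^2+X_2^2+\big(a-\tfrac12\big)Y+a\bar L\alpha+a(a-1)|\alpha|^2+\tfrac i2cT .
\]
Put $J=|w|^{p-2}\bar w$ and $W=|w|^{p/2}$. In this proof all integrals are over $M$, with respect to $dS$. Integration by parts gives
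\begin{multline}\label{energy}
-\RE\int(\mathcal Aw)J=\mathcal D+\int\Big[\Big(a-\frac{2a-1}p\Big)Q+a(1-a)|\alpha|^2\Big]|w|^p\\
+\frac12\RE\int c\,(-iTw)J,
\end{multline}
where
\[
\mathcal D=\int|w|^{p-2}\Big(|Xw|^2+(p-2)\big|X|w|\big|^2\Big)\ge\frac4{pp'}\int|LW|^2 .
\]
Expanding $\int|LW-\frac{\kappa-1}2\alpha W|^2\ge0$ and using $\int Y(W^2)=2\int QW^2$, we find
\begin{equation}\label{ground}
\mathcal D\ge\frac1{pp'}\int\big[2(\kappa-1)Q-(\kappa-1)^2|\alpha|^2\big]|w|^p .
\end{equation}
Add the coefficient of $|w|^p$ in \eqref{ground} to the bracket in \eqref{energy}. The sum is
\[
\lambda Q+\Big(a(1-a)-\frac{(\kappa-1)^2}{pp'}\Big)|\alpha|^2,
\qquad \lambda=\Big(1-\frac2p\Big)\Big(a-\frac1p\Big)+\frac{2\kappa}{pp'} .
\]
We have $\lambda>0$, because $a\ge1/p'\ge1/p$. By \eqref{DF} the sum is at least
\[
\Big(a-\frac{1-\kappa}p\Big)\Big(\kappa+\frac{1-\kappa}p-a\Big)|\alpha|^2+\lambda b_0-\lambda C_0c .
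\]
The hypothesis on $r$ makes both factors in front of $|\alpha|^2$ positive. Apply \eqref{ground} only to $(1-\theta_0)\mathcal D$, with a small fixed $\theta_0>0$. We get
\begin{equation}\label{energy2}
-\RE\int(\mathcal Aw)J\ge\theta_0\mathcal D+\int\Big(\frac{\lambda b_0}2-Cc\Big)|w|^p+\frac12\RE\int c\,(-iTw)J .
\end{equation}

\medskip\noindent\textit{Step Three.} The term containing $T$.

By \eqref{eqT} it suffices to study $E_\mu$. We use the argument of C\'ordoba and C\'ordoba \cite{CC03}. The operators $P_y=e^{y(\Delta_0-\mu^2)}$, $y>0$, are symmetric, preserve positivity and satisfy $P_y1\le1$. Moreover
\[
E_\mu=\frac1{2\sqrt\pi}\int_0^\infty(1-P_y)\,y^{-3/2}\,dy .
\]
The inequalities of Young and Jensen give the pointwise bound
\[
\RE\big(J\,(w-P_yw)\big)\ge\frac1p\big(|w|^p-|P_yw|^p\big)\ge\frac1p(1-P_y)|w|^p .
\]
We also have
\[
(1-P_y)c\ge(1-e^{-y\mu^2})c-ye^{-y\mu^2}\|\Delta_0c\|_{L^\infty}.
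\]
Multiply the first bound by $c\ge0$, integrate over $M$, move $1-P_y$ onto $c$, and integrate in $y$. The result is
\begin{equation}\label{markov}
\RE\int c\,(E_\mu w)J\ge\frac1p\int\Big(\mu c-\frac{\|\Delta_0c\|_{L^\infty}}{2\mu}\Big)|w|^p .
\end{equation}
This is where pseudoconvexity provides the right sign.

\medskip\noindent\textit{Step Four.} Conclusion.

Insert \eqref{eqA} on the left of \eqref{energy2}, and \eqref{eqT} and \eqref{markov} on the right. Fix $\mu$ so large that the term $\mu c$ absorbs all multiples of $c|w|^p$, including those containing $b_1$ and $b_2$, and that the error in \eqref{markov} costs at most $\frac14\lambda b_0\int|w|^p$.

In the terms $L\varphi_1$ and $\bar L\varphi_2$, integrate by parts and use $|XJ|\le(p-1)|w|^{p-2}|Xw|$. H\"older's inequality then gives
\[
\theta_0\mathcal D+\frac{\lambda b_0}4\int|w|^p\le C\Phi\big(\mathcal D^{1/2}|w|_0^{p/2-1}+|w|_0^{p-1}\big).
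\]
Hence $|w|_0\le C\Phi$. Choose $\theta$ in \eqref{Phi} small enough to absorb $|w|_0$. Finally, by interpolation, Sobolev embedding and Proposition \ref{reduction}(1),
\[
|w|_{-1}\le\theta|w|_0+C_\theta\|v\|_{B^{-1/2}_{2,2}}\le\theta|w|_0+C_\theta\|f\|_{L^2}
\]
for every $\theta>0$. Since $|w|_0\approx|v|_r$, the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{One} and \ref{Two}}

The projection $h$ involves $LV$, which is one derivative more than Proposition \ref{boundary} controls. We now show that this derivative costs only a factor $\delta^{-\eps}$.

Fix $0<\eps\le1/2$ and an integer $m\ge1$ with $\eps(m+3)\ge1$. For a word $I$ in the letters $1,2$, let $X^I$ be the corresponding product of $X_1,X_2$, and put $c_I=X^Ic/\delta$. With $d=2\,(m+2)!$, define on $\{0<\delta<t_0\}$
\[
\omega=\Big(\delta^{-\eps d}+\sum_{0\le|I|\le m}c_I^{\,d/(|I|+2)}\Big)^{1/d}.
\]
The exponents in the sum are even integers, so $\omega$ is smooth. Apart from the term $\delta^{-\eps d}$, it is the reciprocal of the tangential scale of Nagel, Stein and Wainger \cite{NSW85}. That term takes the place of finite type.

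\begin{lemma}\label{weight}
We have
\begin{equation}\label{omega}
1\le\omega\le C\delta^{-1/2},\qquad \frac c\delta\le\omega^2,\qquad |X\omega|\le C\omega^2,\qquad \delta|\nu\omega|\le C\omega .
\end{equation}
For every $\theta>0$ there is $C_\theta$ such that, on each level set of $\delta$ and for each real Lipschitz function $W$,
\begin{equation}\label{hardy}
\int\omega^2W^2\,dS\le\theta\int|XW|^2\,dS+C_\theta\int\Big(\frac c\delta+\delta^{-2\eps}\Big)W^2\,dS .
\end{equation}
\end{lemma}

\begin{proof}
The first two statements in \eqref{omega} are clear. We have $|c_I|\le C\omega^{|I|+2}$ for $|I|\le m+1$. For $|I|\le m$ this is the definition, and for $|I|=m+1$ it follows from $1/\delta\le\omega^{m+3}$. Since $\nu\delta=-2$, we also have $\delta\,\nu c_I=2c_I+O(1)$. Differentiating $\omega^d$ now gives the last two statements.

For \eqref{hardy} put
\[
A=\int\omega^2W^2,\qquad B=\int|XW|^2,\qquad A_k=\sum_{|I|=k}\int c_I^2\,\omega^{-2k-2}W^2 .
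\]
At each point one of the terms defining $\omega^d$ is comparable to $\omega^d$. Hence
\[
A\le C\Big(A_0+\dots+A_m+\int\delta^{-2\eps}W^2\Big),\qquad A_0\le\int\frac c\delta W^2 .
\]
For $|I|=k\ge1$ write one factor $c_I$ as $X_jc_{I'}$ and integrate by parts. This gives
\[
A_k\le C\sum_{|I'|=k-1}\int|c_{I'}|\,\omega^{-k}|W|\big(\omega|W|+|XW|\big)\le CA_{k-1}^{1/2}(A+B)^{1/2}.
\]
By induction $A_k\le CA_0^{2^{-k}}(A+B)^{1-2^{-k}}$. Young's inequality completes the proof.
\end{proof}

\begin{proposition}\label{interior}
Let $2\le p<\infty$. There is $\gamma_0=\gamma_0(p,\eps)$ such that the following holds for $\gamma\ge\gamma_0$, with $\|\cdot\|$ the norm of $L^p(D,\delta^\gamma)$. If $H,Z,G\in C^\infty(\overline D)$ are supported in $\{\delta<t_0\}$ and satisfy
\[
\bar LH=0,\qquad H=LZ+G,
\]
then
\[
\|H\|\le C_\gamma\big(\|G\|+\|\bar NZ\|+\|\delta\bar NH\|+\|\delta^{-\eps}Z\|\big).
\]
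\end{proposition}

\begin{proof}
Take $\gamma>p$. Then the integrals below converge, and integration by parts along $\nu$ produces no boundary terms. Since $-iT=\nu-2\bar N$, formula \eqref{comm} gives
\begin{equation}\label{split}
\begin{gathered}
\bar LL=X_1^2+X_2^2-\Theta,\qquad L\bar L=X_1^2+X_2^2+\Theta,\\
\Theta=\tfrac12c\,\nu-c\bar N+\tfrac12(\alpha\bar L-\bar\alpha L).
\end{gathered}
\end{equation}

\medskip\noindent\textit{Step One.} An estimate for $\omega Z$.

In this step $C$ does not depend on $\gamma$. Put $\varphi=\omega^{p-2}\delta^\gamma$ and
\[
A=\|\omega Z\|^p,\qquad \mathcal E=\int|Z|^{p-2}|XZ|^2\varphi,\qquad \mathcal K=\int\frac c\delta|Z|^p\varphi .
\]
From $\bar LH=0$ we get $-(X_1^2+X_2^2)Z+\Theta Z=\bar LG$. Multiply by $|Z|^{p-2}\bar Z\varphi$, integrate over $D$, and take real parts.

By \eqref{omega}, the second order term is at least $\mathcal E-C\mathcal E^{1/2}A^{1/2}$. The term containing $\nu$ equals
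\[
-\frac1{2p}\int|Z|^p\operatorname{div}(c\varphi\nu)\ge\frac{\gamma-C}p\,\mathcal K-CA .
\]
The other two terms of $\Theta$ are bounded in absolute value by
\[
C\|\bar NZ\|A^{1-1/p}+C\mathcal E^{1/2}A^{1/2}.
\]
After an integration by parts, the right side is bounded by
\[
C\|G\|\big(\mathcal E^{1/2}A^{1/2-1/p}+A^{1-1/p}\big).
\]
So for large $\gamma$,
\begin{equation}\label{Zenergy}
\mathcal E+\gamma\mathcal K\le C\big(A+\|G\|^p+\|\bar NZ\|^p\big).
\end{equation}

Apply \eqref{hardy} to $W=|Z|^{p/2}\varphi^{1/2}$ and integrate over the level sets. Since $\int|XW|^2\le C(\mathcal E+A)$, we obtain
\[
A\le C\theta(\mathcal E+A)+C_\theta\mathcal K+C_\theta\|\delta^{-\eps}Z\|^2A^{1-2/p}.
\]
Insert \eqref{Zenergy}. Choose first $\theta$ small and then $\gamma_0$ large. For $\gamma\ge\gamma_0$ the multiples of $A$ on the right are absorbed, and
\begin{equation}\label{omegaZ}
\|\omega Z\|\le C\big(\|G\|+\|\bar NZ\|+\|\delta^{-\eps}Z\|\big).
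\end{equation}

\medskip\noindent\textit{Step Two.} An estimate for $XH$.

From now on $C$ may depend on $\gamma$. We may assume that $\|\delta\bar NH\|\le\|H\|$, as otherwise there is nothing to prove. Put
\[
\psi=\omega^{-2}\delta^\gamma,\qquad \mathcal F=\int|H|^{p-2}|XH|^2\psi .
\]
By \eqref{split}, $-(X_1^2+X_2^2)H=\Theta H$. Multiply by $|H|^{p-2}\bar H\psi$ and integrate as before. By \eqref{omega},
\[
|X\psi|\le C\omega\psi,\qquad |\operatorname{div}(c\psi\nu)|\le C\delta^\gamma,\qquad c\psi\le\delta^{\gamma+1}.
\]
Therefore
\[
\mathcal F\le C\mathcal F^{1/2}\|H\|^{p/2}+C\|H\|^p+\|\delta\bar NH\|\,\|H\|^{p-1},
\]
and so $\mathcal F\le C\|H\|^p$.

\medskip\noindent\textit{Step Three.} Conclusion.

One more integration by parts gives
\begin{align*}
\|H\|^p&=\int(LZ+G)|H|^{p-2}\bar H\,\delta^\gamma\\
&\le C\int|Z|\,|H|^{p-2}|XH|\,\delta^\gamma+\|G\|\,\|H\|^{p-1}\\
&\le C\|\omega Z\|\,\mathcal F^{1/2}\|H\|^{p/2-1}+\|G\|\,\|H\|^{p-1}.
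\end{align*}
By Step Two, $\|H\|\le C(\|\omega Z\|+\|G\|)$. Now use \eqref{omegaZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Two}]
Choose $\eta<\eta(\Omega)$ so that \eqref{range} still holds with $\kappa$ in place of $\kappa(\Omega)$. For all small $\eps>0$, the number $r=s+2\eps-1/p$ then satisfies the hypothesis of Proposition \ref{boundary}.

Let $f\in C^\infty(\overline\Omega)$, and apply Proposition \ref{reduction} to its restriction to $D$. Choose an integer $k\ge s+1$ with $\gamma=p(k-s)\ge\gamma_0$. Let $\chi$ be a smooth function of $\delta$ which is supported in $\{\delta<t_0\}$ and equals $1$ near $\delta=0$. For a partial derivative $\partial^\beta$ of order $k$, put
\[
H=\chi\,\partial^\beta h,\qquad Z=\chi\,\partial^\beta V,\qquad G=H-LZ .
\]
Then $\bar LH=0$.

The commutators of $\partial^\beta$ with $L$ and $\bar N$ have order $k$. By Proposition \ref{reduction}(2), $G$ and $\bar NZ$ are therefore sums of Poisson operators of order $k$ applied to $g$, $g'$ and $v$. So (P2) gives
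\[
\|G\|+\|\bar NZ\|\le C\big([g]_s+[g']_s+[v]_s\big),\qquad \|\delta^{-\eps}Z\|\le C[v]_{s+\eps}.
\]
The functions $\bar NH$ and $(1-\chi)\partial^\beta h$ are supported away from $M$, so they are bounded by $C\|f\|_{L^2}$. Proposition \ref{interior} and (P3) yield
\[
\|h\|_{s,p}\le C\big([g]_s+[g']_s+[v]_{s+\eps}+\|f\|_{L^2}\big).
\]
Combining this with Proposition \ref{boundary} and \eqref{embed}, we arrive at
\begin{equation}\label{final}
\|\B_Df\|_{s,p}\le C\big([g]_{s+3\eps}+[g']_{s+3\eps}+\|f\|_{L^2}\big).
\end{equation}
By Proposition \ref{reduction}(1), the right side is at most $C\|f\|_{W^{s+3\eps,p}(\Omega)}$.

Now let $t\to0$. The functions $\B_Df$, extended by zero, are bounded in $L^2(\Omega)$. Any weak limit is holomorphic and has the same inner products as $f$ with all square-integrable holomorphic functions on $\Omega$. Hence $\B_Df\to\B_\Omega f$ weakly, and so locally uniformly with all derivatives. Fatou's lemma gives
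\[
\|\B_\Omega f\|_{W^{s,p}(\Omega)}\le C\|f\|_{W^{s+3\eps,p}(\Omega)}.
\]
Smooth functions are dense and $\eps$ is arbitrarily small, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{One}]
Suppose first that $2\le q<p\le p_0$. Since $\Omega$ is bounded, we may decrease $p$ and assume that it is finite. The inequality $q<p_0$ is exactly \eqref{range} for $s=0$ and the exponent $q$. So \eqref{final} holds with this exponent for all small $\eps$.

If $3\eps<1/q-1/p$, then $B^{-1/p}_{p,p}(M)\subset B^{3\eps-1/q}_{q,q}(M)$. Proposition \ref{reduction}(1), with the exponent $p$, now gives
\[
\|\B_Df\|_{L^q(D)}\le C\|f\|_{L^p(\Omega)}.
\]
Let $t\to0$ as before.

The case $p_0'\le q<p\le2$ follows by duality, since $\B_\Omega$ is self-adjoint. The case $q\le2\le p$ follows from the $L^2$ bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Holder}]
We may take $\eps$ so small that $s+\eps<\kappa(\Omega)-1$. For large $p$,
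\[
\Lambda_{s+\eps}\subset W^{s+\eps/2,p},\qquad W^{s+\eps/4,p}\subset\Lambda_s,
\]
and \eqref{range} holds for $s+\eps/4$. Theorem \ref{Two} gives the first assertion.

If $\eta(\Omega)=1$, Theorem \ref{Two} covers all $p\ge2$ and $s\ge0$. For $1<p<2$ and $s=0$, use Theorem \ref{One} and the embedding of $W^{\eps,p}$ into $L^{p_1}$ for some $p_1>p$. Interpolating this estimate, for exponents near $1$, with the estimates for the exponent $2$ gives the remaining cases.
\end{proof}

\section{A Smooth Domain with an Irregular Bergman Projection}

This section proves Proposition \ref{Three}. We test on monomials, as in \cite{Dos04} and \cite{Zey13}. The weight is a superposition of logarithms at separated scales, a device familiar from counterexamples to $L^p$ estimates for $\dbar$ \cite{FS91}.

Let $\psi$ be a smooth convex function on $\mathbb R$ which equals $\max(x,0)$ for $|x|\ge1$. Put $r_k=e^{-k^2}$, $n_k=2^{k^4}-1$ and
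\[
\phi(z)=\sum_{k\ge1}\frac1{n_k+1}\,\psi\Big(\log\frac{|z|}{r_k}\Big).
\]
The series converges in $C^\infty(\C)$, and $\phi$ is non-negative and subharmonic. Let $\chi$ be a smooth convex function which vanishes on $(-\infty,1]$ and is positive on $(1,\infty)$. Define
\[
\Omega=\big\{(z_1,z_2)\in\C^2:\ |z_2|^2e^{2\phi(z_1)}+\chi(|z_1|^2)<1\big\}.
\]
This is a bounded Reinhardt domain with a smooth plurisubharmonic defining function. Hence $\eta(\Omega)=1$.

Suppose that $\B_\Omega$ is bounded on $L^p(\Omega)$ for some $p\neq2$. By duality we may take $p>2$. The monomials are orthogonal, so the projection of $|z_2|^{n(p'-2)}z_2^n$ is $\|z_2^n\|_{L^{p'}}^{p'}\|z_2^n\|_{L^2}^{-2}\,z_2^n$. Therefore
\begin{equation}\label{monomial}
\|z_2^n\|_{L^p}\|z_2^n\|_{L^{p'}}\le C\|z_2^n\|_{L^2}^2\qquad(n\ge1).
\end{equation}

Integration in $z_2$ gives
\[
\|z_2^n\|_{L^q}^q=\frac{2\pi}{qn+2}\int_{\chi(|z|^2)<1}e^{-(qn+2)\phi(z)}\big(1-\chi(|z|^2)\big)^{(qn+2)/2}\,dA(z).
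\]
Take $n=n_k$ with $k$ large. We have $(n+1)\phi(z)\ge\log^+(|z|/r_k)$ everywhere. On the disc $|z|\le r_{k-1}/e$, the two sides differ by at most a constant independent of $k$, since the earlier terms of the series vanish there and the later ones are $O(1/n)$. Also $\phi$ is bounded on the region of integration, and $r_{k-1}/r_k=e^{2k-1}$. It follows that
\[
n\|z_2^n\|_{L^2}^2\le Ck^2r_k^2,\qquad
n\|z_2^n\|_{L^p}^p\ge\frac{r_k^2}C,\qquad
n\|z_2^n\|_{L^{p'}}^{p'}\ge\frac{r_k^2}C\,e^{2k(2-p')}.
\]
Thus \eqref{monomial} would give $e^{2k(2-p')/p'}\le Ck^2$ for all large $k$, which is false. \qed

\appendix
\section{Details of Lemma \ref{geometry}}

Choose $\eta<\eta_1<1$ and a defining function $\rho_0$ with $-(-\rho_0)^{\eta_1}$ plurisubharmonic. Then $\Gamma_0=-\log(-\rho_0)$ satisfies $i\partial\dbar\Gamma_0\ge\eta_1\,i\partial\Gamma_0\wedge\dbar\Gamma_0$. For small $b>0$, the Cauchy--Schwarz inequality shows that $\Gamma=\Gamma_0+2b|z|^2$ satisfies
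\[
i\partial\dbar\Gamma\ge\eta\,i\partial\Gamma\wedge\dbar\Gamma+b\,i\partial\dbar|z|^2 .
\]
For $\rho=\rho_0e^{-2b|z|^2}$ this reads
\begin{equation}\label{strict}
\sum\rho_{j\bar k}\zeta_j\bar\zeta_k+\frac{1-\eta}{-\rho}\Big|\sum\rho_j\zeta_j\Big|^2\ge b(-\rho)|\zeta|^2\quad\text{on }\Omega .
\end{equation}
Taking $\zeta=L$ proves the assertions about the sign of $c$.

Pairing both sides with $L^j$ and with $N^j$ verifies the identity
\begin{equation}\label{Lrho}
\bar L\rho_j=\bar\alpha\rho_j+c\,|\partial\rho|^{-2}\overline{L^j}.
\end{equation}
Equivalently, $\bar L(L^j)=\bar\alpha L^j-cN^j$. This gives \eqref{comm}. Next, $\partial\rho(T)=i$ and $\partial\rho(L)=0$, so $\partial\rho([T,L])=-d\partial\rho(T,L)=i\alpha$. This gives \eqref{commT}.

Now let $x\in\partial\Omega$ be a point where $c=0$. Put
\[
\mathsf a=\sum\rho_{j\bar k\bar l}L^j\overline{L^k}\,\overline{N^l},\qquad
\mathsf b=\sum\rho_{\bar k\bar l}\overline{L^k}\,\overline{N^l}.
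\]
At $x$, \eqref{Lrho} gives $\sum_k\rho_{j\bar k}\overline{L^k}=\bar\alpha\rho_j$ and $\sum_j\rho_{j\bar k}L^j=\alpha\rho_{\bar k}$. Differentiating $\sum\rho_jL^j=0$ and $\sum\rho_jN^j=1$, we find at $x$
\begin{align*}
\bar Nc&=\mathsf a+\bar\alpha\sum\rho_j\bar N(L^j)+\alpha\sum\rho_{\bar k}\bar N(\overline{L^k})=\mathsf a-|\alpha|^2-\alpha\mathsf b,\\
\bar L\alpha&=\mathsf a+\bar\alpha\sum\rho_{j\bar k}L^j\overline{N^k}+\alpha\sum\rho_{\bar k}\bar L(\overline{N^k})=\mathsf a+|\alpha|^2-\alpha\mathsf b .
\end{align*}
Thus $\bar Nc=\bar L\alpha-2|\alpha|^2$ at $x$.

Follow the flow of $-\nu$ from $x$ to the level $\rho=-y$. There $c=-y\RE(\bar Nc)(x)+O(y^2)$. Apply \eqref{strict} to $\zeta=L-y\alpha N/(1-\eta)$, divide by $y$, and let $y\to0$. We get
\[
-\RE\bar Nc-\frac{|\alpha|^2}{1-\eta}\ge b|\partial\rho|^2\quad\text{at }x .
\]
Since $1/(1-\eta)=1+\kappa$, this says that $Q-(\kappa-1)|\alpha|^2>0$ on the compact set $\partial\Omega\cap\{c=0\}$. Hence $Q-(\kappa-1)|\alpha|^2+C_0c$ is positive on $\partial\Omega$ for large $C_0$. It is then bounded below by a positive constant on a collar, which proves \eqref{DF}.

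\section{Details of Lemma \ref{small}}

We first recall the usual consequence of freezing coefficients. Let $S\in\Psi^0$. Suppose that, in a fixed finite atlas and for every $x$, the principal symbol $\sigma_S(x,\cdot)$ is a Fourier multiplier of $L^p(\mathbb R^3)$ with norm at most $A>0$. Then
\begin{equation}\label{freeze}
|Sw|_0\le CA|w|_0+C_{S,A}|w|_{-1},
\end{equation}
with $C$ independent of $S$.

To see this, cover $M$ by small balls with bounded overlap. On a ball centered at $x_i$, the operator with symbol $\sigma_S(x,\xi)-\sigma_S(x_i,\xi)$ has norm at most $A$ once the radius is small enough. This follows by expanding the symbol in spherical harmonics. Commutators of $S$ with a subordinate partition of unity have order $-1$. Summing $p$-th powers over the balls gives \eqref{freeze}.

Let $\sigma$ be the principal symbol of $R$. Choose $\chi\in C_c^\infty(\C)$ equal to $1$ near $0$. For $0<\vartheta<1$ put
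\[
\sigma_\vartheta=\sigma\,\chi\big(\ell/(\vartheta\tau)\big)\quad\text{for }\tau>0,\qquad \sigma_\vartheta=0\quad\text{for }\tau\le0 .
\]
The symbol $\sigma-\sigma_\vartheta$ vanishes near $\Sigma$. So it is a smooth multiple of $1-\tau/e$, which is the principal symbol of $E^{-1}(E+iT)$. Thus
\[
R\in R_\vartheta+\Psi^{-1}(E+iT)+\Psi^{-1},
\]
where $R_\vartheta\in\Psi^0$ has principal symbol $\sigma_\vartheta$.

For fixed $x$, use $(\ell,\tau)\in\C\times\mathbb R$ as linear coordinates for $\xi$. Since $\sigma$ vanishes on $\Sigma$, the functions $\vartheta^{-1}\sigma_\vartheta(x,\vartheta\ell,\tau)$ satisfy Mikhlin's condition uniformly in $x$ and $\vartheta$. Multiplier norms are invariant under linear changes of variable. So \eqref{freeze} applies to $R_\vartheta$ with $A=C\vartheta$, and taking $\vartheta$ small proves the lemma.

\end{document}
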